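\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{problem}{Problem}
\newtheorem*{note}{Note}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\RD}{RD}

\begin{document}
\title{The Problem of Resolvents for Superpositions\\ of Bounded Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

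\begin{abstract}
We prove lower bounds in Hilbert's problem of resolvents when the auxiliary equations are arbitrary and only the depth of their nesting is bounded. Suppose that the general equation of degree $n$ is solved by $r$ layers of algebraic functions of $d$ variables. Each layer may contain any number of functions of any degree, and rational operations and radicals are not counted. We show that $n<5(2d)^r$. For an explicit algebraic function of $N$ variables we show that $rd\ge N$. Thus Kolmogorov's superposition theorem has no algebraic counterpart, whatever depth and number of variables are prescribed. The proofs use critical manifolds in characteristic $2$.
\end{abstract}

Hilbert \cite{Hi1,Hi2} asked for the least number $d$ such that a root of the general equation
\begin{equation}\label{general}
x^n+a_1x^{n-1}+\cdots+a_n=0
\end{equation}
over $\C$ is a superposition of rational operations and algebraic functions of $d$ variables. This number was defined precisely by Brauer \cite{Br} and by Arnold and Shimura \cite{AS}, and is called the resolvent degree $\RD(n)$; see also \cite{FW1}. The best upper bound for large $n$, due to Reichstein and Scavia \cite{RS}, is $\RD(n)\le n-2-\lfloor\sqrt{n-2}\rfloor$. It is not known whether $\RD(n)>1$ for any $n$. For continuous functions Hilbert's expectation proved wrong: by Kolmogorov's theorem \cite{Ko}, additions and \emph{two} layers of functions of one variable produce every continuous function on a cube of any dimension.

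The known lower bounds restrict the auxiliary equations severely. Tschebotar\"ow \cite{Ts} considered one resolvent, obtained without auxiliary irrationalities, and derived from a chain of critical manifolds the bound $\lfloor (n-1)/2\rfloor$ for the number of its parameters, the Galois group being alternating. For the symmetric group, the theory of essential dimension gives $\lfloor n/2\rfloor$ (Buhler and Reichstein \cite{BR}) and, for $n\ge7$, $\lfloor (n+1)/2\rfloor$ (Duncan \cite{Du}). Farb, Kisin and Wolfson \cite{FKW2} formalized classes of auxiliary irrationalities, and there are bounds for one resolvent preceded by an extension of bounded degree or of degree prime to a given prime; see \cite{FW2,Sh}. The theorems of Arnold \cite{Ar}, Lin \cite{Li}, Khovanskii \cite{Kh} and Abhyankar \cite{Ab} treat nested functions, but forbid division. Hilbert's count of Taylor coefficients applies to formulas of bounded size, and says nothing once all rational functions are admitted. Tschebotar\"ow left the extension of his method to irrational resolvents as the first of two closing questions.

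We carry out this extension for superpositions of any given depth. A superposition has \emph{type} $(d_1,\dots,d_r)$ if it can be arranged in $r$ layers, the $i$-th of which consists of algebraic functions of $d_i$ variables, applied to quantities obtained earlier. Neither the number nor the degrees of the functions in a layer are bounded. Before, between and after the layers one may use any number of rational operations, division included, and of radicals. Kolmogorov's formula has the shape of a superposition of type $(1,1)$. We know of no earlier result which excludes even this type for any algebraic function.

Our main result (Theorem \ref{main}) is the following. \emph{If a root of equation \eqref{general} is a superposition of type $(d_1,\dots,d_r)$, then}
\begin{equation}\label{bound}
n<5\cdot 2^r\,d_1d_2\cdots d_r .
\end{equation}
For $r=0$ this is the theorem of Ruffini and Abel. For each fixed $r\ge1$ it says that the number of variables must grow as a power of $n$. If all auxiliary equations of degree less than $m$, where $m\ge5$, are also admitted without being counted, the same inequality holds with $m$ in place of $5$.

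The second result (Theorem \ref{explicit}) measures a function by its number of variables. \emph{Let $e_i=(4^i-1)/3$. If a root of}
\[
y^{e_{N+1}}+a_Ny^{e_N}+\cdots+a_2y^{5}+a_1y+1=0
\]
\emph{is a superposition of type $(d_1,\dots,d_r)$, then $d_1+\cdots+d_r\ge N$.} The type $(N)$ attains this bound.

These results do not prove that $\RD(n)>1$, since the equation which escapes $r$ layers depends on $r$. They prove that no bound on the depth and on the number of variables together can serve for all algebraic functions.

The obstacle to using critical manifolds is that in characteristic zero the inertia along them can be removed by radicals. In characteristic $p$ the original equation induces on a critical manifold a residual equation, whose Galois group may act nontrivially on the inertia group. We show that in this case the auxiliary equations cannot remove the inertia without solving the residual equation. So either the first $r-1$ layers already solve the residual equation, or the last layer loses a parameter on the critical manifold. This alternative permits an induction on the depth.

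Several ingredients have precedents. That inertia forces the loss of a parameter is the principle behind \cite{Ts} and \cite{BR}. The passage to residue fields in Theorem \ref{special} is a layer-by-layer form of a result of Reichstein \cite[Section 5]{Re}. Wild ramification was used to bound essential dimension by Farb, Kisin and Wolfson \cite{FKW1}, and nonsolvable residue extensions were used by P\'al \cite{Pa} to construct curves without solvable points. Commutator arguments in wreath products, akin to the one in Theorem \ref{persist}, occur in Haran's work on Hilbertian fields \cite{Ha}.

\begin{center}\section{Critical manifolds and residual equations}\end{center}

Let $k$ be an algebraically closed field of constants, $K$ a field containing $k$, and $\ov K$ an algebraic closure of $K$. For a subfield $F$ of $\ov K$ we write $\ov F$ for its algebraic closure in $\ov K$ and put $\Gamma_F=\Aut(\ov F/F)$. This is a profinite group whose fixed field is the perfect closure of $F$. By an \emph{equation} we mean a finite Galois extension $L/K$. We denote its group by $G$ and the restriction map by $\rho\colon\Gamma_K\to G$.

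We approach a critical manifold by means of a valuation. Let $v$ be a Krull valuation of $\ov K$, not necessarily trivial on $k$. A valuation given on a subfield is always extended to $\ov K$ in some way. The residue field of a subfield $F$ is written $Fv$. We use the following standard facts \cite[Chapters 3 and 5]{EP}.

\begin{enumerate}[(V1)]
\item The field $\ov Fv$ is an algebraic closure of $Fv$. If $v$ is trivial on $F$, it is trivial on $\ov F$.
\item If $F\supset k$ has finite transcendence degree, then $\trdeg_{kv}Fv\le\trdeg_kF$. The inequality is strict if $v$ is trivial on $k$ and nontrivial on $F$.
\item The elements of $\Gamma_F$ which preserve the valuation ring of $\ov F$ form a closed subgroup, the decomposition group. It maps continuously onto $\Gamma_{Fv}$. The kernel, called the inertia group, is prosolvable. For $F=K$ we write this as
\[
1\longrightarrow I\longrightarrow D\stackrel{\pi}{\longrightarrow}\Gamma_{Kv}\longrightarrow1 .
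\]
\item For an equation $L/K$, the group $D_L=\rho(D)$ is the stabilizer in $G$ of the valuation ring of $L$, and $I_L=\rho(I)$ is the kernel of the action of $D_L$ on $Lv$. The fixed field $K'$ of $D_L$ in $Lv$ is purely inseparable over $Kv$.
\end{enumerate}

We call $Lv/K'$ the \emph{residual equation}. Its group is $D_L/I_L$.

\begin{lemma}\label{flag}
Let $O$ be a regular local ring with regular system of parameters $s_1,\dots,s_h$. Its field of fractions has a valuation whose ring dominates $O$, has the same residue field as $O$, and is preserved by every automorphism of $O$ that fixes all the $s_j$.
\end{lemma}

\begin{proof}
For $h=0$ take the trivial valuation. For $h>0$ the localization of $O$ at $(s_1)$ is a discrete valuation ring, whose residue field is the field of fractions of the regular local ring $O/(s_1)$. Compose its valuation with the one attached by induction to $O/(s_1)$ and the images of $s_2,\dots,s_h$.
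\end{proof}

We need two critical manifolds. The first belongs to the general equation \eqref{general}, for which $L=k(x_1,\dots,x_n)$, $K=k(a_1,\dots,a_n)$ and $G=S_n$. For $2\ell\le n$, let $Z$ be the manifold in the space of the roots on which $\ell$ pairs of roots coincide:
\begin{equation}\label{pairs}
x_1=x_2,\qquad x_3=x_4,\qquad\dots,\qquad x_{2\ell-1}=x_{2\ell}.
\end{equation}
Coordinates on $Z$ are the double roots $y_1,\dots,y_\ell$ and the remaining roots $z_1,\dots,z_{n-2\ell}$. Let $b$ and $c$ denote the systems of elementary symmetric functions of the $y_i$ and of the $z_j$.

\begin{lemma}\label{pairlemma}
Let $k$ have characteristic $2$. For the general equation of degree $n\ge2\ell$ there is a valuation $v$, trivial on $k$, whose residual equation is $k(y,z)/k(b,c)$. The residue of $x_{2i-1}$ and of $x_{2i}$ is $y_i$, and $I_L$ contains the transpositions $(2i-1,2i)$, for $1\le i\le\ell$.
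\end{lemma}

\begin{proof}
Let $O$ be the localization of $k[x_1,\dots,x_n]$ at the ideal of $Z$. Its residue field is $k(y,z)$. Put $t_i=x_{2i-1}+x_{2i}$ and $u_i=x_{2i-1}x_{2i}$. In characteristic $2$ the $t_i$ form a regular system of parameters of $O$. So do the elements
\[
s_j=\sum_{i=1}^{\ell}t_iu_i^{\,j-1}\qquad(j=1,\dots,\ell),
\]
because $\det(u_i^{\,j-1})$ reduces to the Vandermonde determinant of $y_1^2,\dots,y_\ell^2$, which is not zero. Let $v$ be the valuation attached to the $s_j$ by Lemma \ref{flag}, so that $Lv=k(y,z)$.

The stabilizer of $Z$ in $S_n$ is $(S_2\wr S_\ell)\times S_{n-2\ell}$. It fixes every $s_j$, and so lies in $D_L$. Conversely, $D_L$ preserves the ideal of polynomials of positive value, which is the ideal of $Z$. Hence $D_L$ equals this stabilizer. It acts on $k(y,z)$ through $S_\ell\times S_{n-2\ell}$, and the transpositions $(2i-1,2i)$ act trivially.
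\end{proof}

The second manifold belongs to an equation of Dickson \cite{Di}. Let $k$ have characteristic $p$ and let $q$ be a power of $p$. Let $x_1,\dots,x_h$ be independent variables and $W$ their span over $\F_q$. Then
\begin{equation}\label{dickson}
\prod_{w\in W}(X-w)=X^{q^h}+c_{h-1}X^{q^{h-1}}+\cdots+c_1X^q+c_0X,
\end{equation}
and $k(c_0,\dots,c_{h-1})$ is the field of invariants of $\GL(W)=\GL_h(\F_q)$ in $k(x_1,\dots,x_h)$. In particular the $c_i$ are algebraically independent. We call $k(x_1,\dots,x_h)/k(c_0,\dots,c_{h-1})$ the \emph{Dickson equation of rank $h$}. On the manifold $x_h=0$ its roots coincide in sets of $q$.

\begin{lemma}\label{dicksonlemma}
Let $v$ be the order of vanishing along $x_h=0$. The residual equation of the Dickson equation of rank $h$ is the Dickson equation of rank $h-1$. The group $D_L$ is the stabilizer of the line $\F_qx_h$, and $I_L$ contains the transvections
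\[
\tau_\lambda\colon w\mapsto w+\lambda(w)x_h,\qquad \lambda\in(W/\F_qx_h)^* .
\]
\end{lemma}

\begin{proof}
We have $Lv=k(x_1,\dots,x_{h-1})$. A linear substitution preserves $v$ exactly when it preserves the ideal $(x_h)$. The group of these substitutions acts on $Lv$ through its quotient $\GL(W/\F_qx_h)$, in which the $\tau_\lambda$ have trivial image.
\end{proof}

\begin{center}\section{Persistence of inertia groups}\end{center}

Fix a class of finite groups, to be called \emph{small}, which contains the cyclic groups and is closed under subgroups, quotients and extensions. Equations with small group will not be counted in a superposition. The main example is the class of solvable groups. Another, for a given $m\ge5$, consists of the groups no subgroup of which has $A_m$ as a quotient. This class is closed under extensions because $A_m$ is simple, and it contains the group of every polynomial of degree less than $m$.

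For a profinite or finite group $\Gamma$, let $\Gamma^\circ$ be the intersection of the open normal subgroups with small quotient.

\begin{lemma}\label{core}
A continuous homomorphism $\varphi\colon\Gamma\to\Delta$ of profinite groups satisfies $\varphi(\Gamma^\circ)=\varphi(\Gamma)^\circ\subset\Delta^\circ$. Moreover $(\Gamma^\circ)^\circ=\Gamma^\circ$. In particular, every continuous homomorphism from $\Gamma^\circ$ to a prosolvable group is trivial.
\end{lemma}

\begin{proof}
Call a profinite group pro-small if all its finite continuous quotients are small. This property passes to closed subgroups, quotients and extensions. The open normal subgroups with small quotient are closed under finite intersections. By compactness, $\Gamma^\circ$ is therefore the least closed normal subgroup with pro-small quotient.

The image of $\Gamma$ in $\Delta/\Delta^\circ$ is pro-small, so $\varphi(\Gamma^\circ)\subset\Delta^\circ$. In the same way $\varphi(\Gamma^\circ)\subset\varphi(\Gamma)^\circ$, and the reverse inclusion holds because $\varphi(\Gamma)/\varphi(\Gamma^\circ)$ is pro-small. Finally, $(\Gamma^\circ)^\circ$ is normal in $\Gamma$, and the quotient is an extension of pro-small groups. Hence $(\Gamma^\circ)^\circ\supset\Gamma^\circ$.
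\end{proof}

For a field $M$, let $M^\circ$ be the fixed field of $\Gamma_M^\circ$ in $\ov M$. It is perfect and normal over $M$, and $\Gamma_{M^\circ}=\Gamma_M^\circ$. By Lemma \ref{core} we have $(M^\circ)^\circ=M^\circ$, and $M\subset M_1$ implies $M^\circ\subset M_1^\circ$. Thus $M^\circ$ is what one obtains from $M$ by repeatedly adjoining radicals and solving equations with small group.

We call an equation \emph{simple} if $G^\circ\ne1$ and every proper normal subgroup of $G^\circ$ is central in $G^\circ$. The group $G^\circ$ is perfect by Lemma \ref{core}, so it is then not abelian. If $A_m$ is not small, the general equation of degree $n\ge m$ is simple, with $G^\circ=A_n$. If $\PSL_2(\F_q)$ is not small, which forces $q\ge4$, then the Dickson equation of rank $h\ge2$ is simple, with $G^\circ=\SL_h(\F_q)$. Indeed, every proper normal subgroup of $\SL_h(\F_q)$ is central, and $\PSL_2(\F_q)$ is a quotient of a subgroup of $\PSL_h(\F_q)$.

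\begin{lemma}\label{dichotomy}
Let $L/K$ be simple, and let $M=M^\circ$ be a normal algebraic extension of $K$ which does not contain $L$. Then $\rho(\Gamma_M)=G^\circ$.
\end{lemma}

\begin{proof}
The group $H=\rho(\Gamma_M)$ is nontrivial and normal in $G$, and $H=H^\circ\subset G^\circ$ by Lemma \ref{core}. So $H$ is not abelian, and cannot be a proper subgroup of $G^\circ$.
\end{proof}

\begin{definition}
Let $L/K$ be an equation and $v$ a valuation, with residual equation $Lv/K'$. A \emph{guard} of $v$ is a simple equation $L'/K'$, with $L'\subset Lv$, such that the centralizer of $I_L$ in $D_L$ has abelian image in $\Gal(L'/K')$.
\end{definition}

In residue characteristic zero there are no guards, because $I_L$ is then central in $D_L$. The two manifolds of Section 1 do have them.

\begin{theorem}\label{guards}
\begin{enumerate}[(a)]
\item In Lemma \ref{pairlemma}, if $A_\ell$ is not small, the equation $k(y,c)/k(b,c)$ of the double roots is a guard of $v$.
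\item In Lemma \ref{dicksonlemma}, if $h\ge3$ and $\PSL_2(\F_q)$ is not small, the Dickson equation of rank $h-1$ is a guard of $v$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both equations are simple. In (a), a permutation which commutes with all the transpositions $(2i-1,2i)$ preserves each pair in \eqref{pairs}, and so fixes every $y_i$. In (b), let $g\in D_L$ multiply $x_h$ by $\mu$ and induce $\ov g$ on $W/\F_qx_h$. Then $g\tau_\lambda g^{-1}=\tau_{\lambda'}$ with $\lambda'=\mu\,\lambda\circ\ov g^{\,-1}$. If $g$ commutes with every $\tau_\lambda$, then $\ov g$ is the scalar $\mu$.
\end{proof}

We return to an arbitrary valuation $v$ of $\ov K$. To a normal algebraic extension $R=R^\circ$ of $Kv$ we attach the closed subgroup
\begin{equation}\label{ER}
E_R=\bigl(\pi^{-1}(\Gamma_R)\bigr)^\circ\subset D .
\end{equation}
Lemma \ref{core} gives
\[
E_R=E_R^\circ\subset\Gamma_K^\circ,\qquad \pi(E_R)=\Gamma_R,\qquad E_{R_1}\subset E_R\ \text{ if }\ R\subset R_1 .
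\]
Below, to fix a field means to fix each of its elements.

\begin{lemma}\label{fixing}
Suppose that $E_R$ fixes a subfield $F$ of $\ov K$. Then:
\begin{enumerate}[(a)]
\item $Fv\subset R$;
\item if $\ov Fv\subset R$, then $E_R$ fixes $\ov F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $Fv$ is fixed by $\pi(E_R)=\Gamma_R$, and $R$ is perfect. This proves (a). In (b), the group $E_R$ acts on $\ov F$ over $F$, preserves its valuation ring and fixes its residue field. Hence it acts through the inertia group of $F$, which is prosolvable. By Lemma \ref{core} the action is trivial.
\end{proof}

The next theorem explains the word ``guard'': as long as the guard is unsolved, a noncentral part of the inertia remains.

\begin{theorem}\label{persist}
Let $L/K$ be an equation and $L'/K'$ a guard of $v$. If $L'\not\subset R$, then the subgroup $\rho(I\cap E_R)$ of $G^\circ$ is not central in $G^\circ$.
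\end{theorem}

\begin{proof}
Put $H=\rho(E_R)$. It is a perfect subgroup of $D_L\cap G^\circ$. The field $R$ is perfect, and so contains $K'$. The image of $H$ in $\Gal(L'/K')$ is the image of $\pi(E_R)=\Gamma_R$. By Lemma \ref{dichotomy} this is $\Gal(L'/K')^\circ$, which is not abelian. Hence $H$ does not centralize $I_L$.

Both $I$ and $E_R$ are normal subgroups of $\pi^{-1}(\Gamma_R)$. Therefore $[I,E_R]\subset I\cap E_R$, and
\[
[I_L,H]\subset\rho(I\cap E_R).
\]
Suppose that the right side is central in $G^\circ$. Then, for each $\sigma\in I_L$, the map $g\mapsto\sigma g\sigma^{-1}g^{-1}$ is a homomorphism from $H$ to the centre of $G^\circ$. It is trivial because $H$ is perfect. So $H$ centralizes $I_L$, a contradiction.
\end{proof}

\begin{center}\section{The problem of resolvents of a given type}\end{center}

A \emph{type} is a finite sequence $\dd=(d_1,\dots,d_r)$ of nonnegative integers. We write $(\dd,d)$ for $(d_1,\dots,d_r,d)$. Define subfields $K^{\dd}$ of $\ov K$ by
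\begin{equation}\label{tower}
K^{\varnothing}=K^\circ,\qquad K^{(\dd,d)}=\Bigl(K^{\dd}\cdot\prod_F\ov F\Bigr)^{\circ},
\end{equation}
where the compositum runs over all fields $F$ with $k\subset F\subset K^{\dd}$ and $\trdeg_kF\le d$. Thus the new layer adjoins, at once, everything that is algebraic over $k(u_1,\dots,u_d)$ for some $u_1,\dots,u_d\in K^{\dd}$. The elements of $K^{\dd}$ are the \emph{superpositions of type $\dd$}, and an equation $L/K$ is \emph{solvable in type $\dd$} if $L\subset K^{\dd}$.

The following properties are immediate by induction on $r$. The field $K^{\dd}$ is normal over $K$ and equals $(K^{\dd})^\circ$. In particular, it contains all the roots of an irreducible polynomial over $K$ if it contains one. We have $K^{(\dd,0)}=K^{\dd}$. If $K\subset K_1$, then $K^{\dd}\subset K_1^{\dd}$, with equality when $K_1\subset K^\circ$. In particular $(K')^{\dd}=(Kv)^{\dd}$ for a residual equation. For residue fields the field of constants is always $kv$.

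When the small groups are the solvable ones, the two classical problems read as follows.

\begin{problem}[Klein's problem, radicals being admitted]
Find the least $d$ such that a given equation is solvable in type $(d)$.
\end{problem}

\begin{problem}[Hilbert's problem]
Find the least $d\ge1$ such that a given equation is solvable in type $(d,\dots,d)$, for some number of layers.
\end{problem}

For the general equation over $\C$ the second number is $\RD(n)$, since radicals are themselves algebraic functions of one variable. The union of the fields $K^{(d,\dots,d)}$ is the level $d$ closure of $K$ studied in \cite{AS} and \cite[Section 6]{Re}.

We return to an arbitrary class of small groups, and show that the type of a superposition is preserved on passing to residues.

\begin{theorem}\label{special}
Let $v$ be a valuation of $\ov K$, and let $E_{\dd}$ be the group \eqref{ER} attached to $R=(Kv)^{\dd}$. Then $E_{\dd}$ fixes $K^{\dd}$, and $(K^{\dd})v\subset(Kv)^{\dd}$.
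\end{theorem}

\begin{proof}
The second assertion follows from the first by Lemma \ref{fixing}(a). The first holds for the empty type, since $E_\varnothing\subset\Gamma_K^\circ$. Assume both for $\dd$, and put $E=E_{(\dd,d)}$. As $E\subset E_{\dd}$, the group $E$ fixes $K^{\dd}$.

Let $F$ be one of the fields in \eqref{tower}. Then $kv\subset Fv\subset(Kv)^{\dd}$, and $\trdeg_{kv}Fv\le d$ by (V2). Hence $\ov Fv\subset(Kv)^{(\dd,d)}$ by (V1), and $E$ fixes $\ov F$ by Lemma \ref{fixing}(b). Thus $E$ fixes the compositum $M$ in \eqref{tower}. It follows that $E=E^\circ\subset\Gamma_M^\circ$, so $E$ fixes $M^\circ=K^{(\dd,d)}$.
\end{proof}

\begin{corollary}
\begin{enumerate}[(a)]
\item If $t_1,\dots,t_s$ are independent variables over $K$, then $\ov K\cap K(t_1,\dots,t_s)^{\dd}=K^{\dd}$.
\item If the general equation of degree $n$ is solvable in type $\dd$, so are those of lower degree.
\item Let $k$ have characteristic $0$, let $p$ be a prime, and let $f\in\mathbb Z[a_1,\dots,a_N][X]$ be monic. If all the roots of $f$ lie in $k(a_1,\dots,a_N)^{\dd}$, then all the roots of $f$ modulo $p$ lie in $k_0(a_1,\dots,a_N)^{\dd}$, for some algebraically closed field of constants $k_0$ of characteristic $p$.
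\end{enumerate}
\end{corollary}

\begin{proof}
In each case we apply Theorem \ref{special}. For (a), Lemma \ref{flag} gives a valuation of $K(t_1,\dots,t_s)$ which is trivial on $K$ and has residue field $K$. After extending it, the residue map is a $K$-isomorphism of $\ov K$ onto the algebraic closure of the residue field. For (b), take the order of vanishing along $a_n=0$. For (c), extend the $p$-adic valuation of $\mathbb Q$ to $k$, put $k_0=kv$, and take the Gauss extension to $k(a_1,\dots,a_N)$, whose residue field is $k_0(a_1,\dots,a_N)$. In (b) and (c) the roots of the polynomial lie in the valuation ring, and their residues are all the roots of its reduction.
\end{proof}

Although a layer contains arbitrarily many functions, a simple equation is solved by just one of them, up to an abelian extension. This function plays the part of the resolvent.

\begin{theorem}\label{single}
Let $L/K$ be a simple equation which is solvable in type $(\dd,d)$ but not in type $\dd$. Then there is a field $F$, with $k\subset F\subset K^{\dd}$ and $\trdeg_kF\le d$, such that $\rho(\Gamma_{K^{\dd}\ov F})$ is a central subgroup of $G^\circ$.
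\end{theorem}

\begin{proof}
Put $\Gamma=\Gamma_{K^{\dd}}$. By Lemma \ref{dichotomy}, $\rho(\Gamma)=G^\circ$. For each $F$ in \eqref{tower}, the group $\Lambda_F=\Gamma_{K^{\dd}\ov F}$ is the kernel of the action of $\Gamma$ on $\ov F$. It is closed and normal in $\Gamma$, so $\rho(\Lambda_F)$ is either central in $G^\circ$ or equal to $G^\circ$. Suppose that the second case holds for every $F$.

If two normal subgroups $\Lambda,\Lambda'$ of $\Gamma$ map onto the perfect group $G^\circ$, so does $\Lambda\cap\Lambda'\supset[\Lambda,\Lambda']$. Hence every finite intersection of the $\Lambda_F$ maps onto $G^\circ$. The fibres of $\rho$ are compact, so the intersection of all the $\Lambda_F$ maps onto $G^\circ$ as well. This intersection is $\Gamma_M$, where $M$ is the compositum in \eqref{tower}. By Lemma \ref{core}, $\rho(\Gamma_M^\circ)=(G^\circ)^\circ=G^\circ\neq1$. This contradicts $L\subset M^\circ$.
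\end{proof}

\begin{center}\section{Necessary conditions for solvability in a given type}\end{center}

We can now prove the alternative described in the introduction.

\begin{theorem}\label{descent}
Let $L/K$ be a simple equation, $v$ a valuation trivial on $k$, and $L'/K'$ a guard of $v$. Suppose that $L/K$ is solvable in type $(\dd,d)$, where $d\ge1$. Then either the guard $L'/K'$ is solvable in type $\dd$, or the whole residual equation $Lv/K'$ is solvable in type $(\dd,d-1)$.
\end{theorem}

\begin{proof}
Suppose that $L'\not\subset(Kv)^{\dd}$. Put $J=I\cap E_{\dd}$. By Theorem \ref{special} the group $J$ fixes $K^{\dd}$, and by Theorem \ref{persist} its image $\rho(J)$ is not central in $G^\circ$. In particular $L\not\subset K^{\dd}$. Let $F\subset K^{\dd}$ be the field given by Theorem \ref{single}.

We claim that $v$ is nontrivial on $F$. Otherwise it is trivial on $\ov F$, and the residue map is injective on $\ov F$. An element of $J$ fixes $F$, hence maps $\ov F$ to itself, and it does not change residues. So it fixes $\ov F$. Then $J\subset\Gamma_{K^{\dd}\ov F}$, and $\rho(J)$ is central by the choice of $F$. This contradiction proves the claim.

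By (V2) we now have $\trdeg_kFv\le d-1$. Also $Fv\subset(Kv)^{\dd}$, by Theorem \ref{special}. Therefore
\[
\ov Fv\subset(Kv)^{(\dd,d-1)} .
\]
Put $E=E_{(\dd,d-1)}$. It lies in $E_{\dd}$, so it fixes $K^{\dd}$, and it fixes $\ov F$ by Lemma \ref{fixing}(b). By the choice of $F$ the group $\rho(E)$ is abelian, and since $E=E^\circ$ it is trivial. Thus $E$ fixes $L$, and Lemma \ref{fixing}(a) gives $Lv\subset(Kv)^{(\dd,d-1)}$.
\end{proof}

By a \emph{chain of length $s$} we mean a sequence of simple equations $L_1/K_1,\dots,L_s/K_s$ in which each equation after the first is a guard of a valuation, trivial on $k$, of the preceding one. The following is the counterpart for irrational resolvents of the chain theorem \cite[Theorem 6]{Ts}.

\begin{theorem}\label{chain}
If the first equation of a chain of length $s$ is solvable in type $(d_1,\dots,d_r)$, then $d_1+\cdots+d_r\ge s$.
\end{theorem}

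\begin{proof}
Zeros at the end of a type may be dropped, and a simple equation is not solvable in the empty type. So we may assume that $r\ge1$ and $d_r\ge1$. This settles $s=1$. If $s>1$, then in either case of Theorem \ref{descent} the second equation is solvable in type $(d_1,\dots,d_{r-1},d_r-1)$. It begins a chain of length $s-1$, and we conclude by induction.
\end{proof}

As a first example we take the Dickson equation, and lift it to characteristic zero.

\begin{theorem}\label{explicit}
Let $q$ be a power of a prime $p$ such that $\PSL_2(\F_q)$ is not small; for the class of solvable groups this means $q\ge4$. Let $k$ have characteristic $0$ or $p$, let $N\ge1$, and put $K=k(a_1,\dots,a_N)$ and $e_i=(q^i-1)/(q-1)$. If a root of
\[
Q(Y)=Y^{e_{N+1}}+a_NY^{e_N}+\cdots+a_2Y^{e_2}+a_1Y+1
\]
lies in $K^{(d_1,\dots,d_r)}$, then $d_1+\cdots+d_r\ge N$.
\end{theorem}

\begin{proof}
Put $\dd=(d_1,\dots,d_r)$. The polynomial $Q$ is linear in $a_1$, and the coefficient $Y$ of $a_1$ does not divide $Q$. So $Q$ is irreducible, and all its roots lie in $K^{\dd}$. By part (c) of the Corollary we may assume that $k$ has characteristic $p$.

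Let $L_1/K_1$ be the Dickson equation \eqref{dickson} of rank $h=N+1$. Choose $\gamma\in K_1^\circ$ with $\gamma^{q^h-1}=c_0$. The elements $c_i\gamma^{q^i-q^h}$, $1\le i\le N$, are algebraically independent over $k$, because together with $\gamma$ they generate $K_1(\gamma)$. We identify them with the $a_i$. Then $K\subset K_1^\circ$, and so $K^{\dd}\subset K_1^{\dd}$. On replacing $X$ by $\gamma X$ and dividing by $\gamma^{q^h}$, the polynomial \eqref{dickson} becomes $XQ(X^{q-1})$. Since $K_1^{\dd}$ is closed under radicals, it contains $L_1$.

By Theorem \ref{guards}(b), the Dickson equations of ranks $N+1,N,\dots,2$ form a chain of length $N$. It remains to apply Theorem \ref{chain}.
\end{proof}

Thus, for the class of solvable groups and in every characteristic, $k(a_1,\dots,a_N)^{(d_1,\dots,d_r)}$ is not algebraically closed when $N>d_1+\cdots+d_r$. For $k=\C$, $q=4$ and $N=1$ the polynomial $Q$ is Bring's quintic. For $N=3$ we find that the function of three variables defined by
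\[
y^{85}+ay^{21}+by^5+cy+1=0
\]
is a superposition neither of type $(2)$ nor of Kolmogorov's type $(1,1)$.

We come to the general equation. Here the guard is only a part of the residual equation, and we use the two cases of Theorem \ref{descent} separately.

\begin{theorem}\label{main}
Let $k$ have characteristic $0$ or $2$, and let $m\ge5$ be such that $A_m$ is not small. Let $d_1,\dots,d_r$ be positive integers. If a root of the general equation of degree $n$ is a superposition of type $(d_1,\dots,d_r)$, then
\[
n<m\cdot2^r\,d_1d_2\cdots d_r .
\]
\end{theorem}

\begin{proof}
The general polynomial is irreducible, so all its roots are superpositions of the given type. By parts (b) and (c) of the Corollary, it is enough to show, for $k$ of characteristic $2$, that the general equation of degree $m2^rd_1\cdots d_r$ is not solvable in type $(d_1,\dots,d_r)$. For $r=0$ this holds because the equation of degree $m$ is simple. By induction on $r$ it suffices to prove the following statement.
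\begin{quote}
$(*)$\quad If the general equation of degree $\ell\ge m$ is not solvable in type $\dd$, then for every $d\ge1$ the general equation of degree $2\ell d$ is not solvable in type $(\dd,d)$.
\end{quote}

We prove $(*)$ by induction on $d$. Suppose that the general equation of degree $2\ell d$ is solvable in type $(\dd,d)$. Take the valuation of Lemma \ref{pairlemma}, along which $\ell$ pairs of roots coincide. Its residual equation is $k(y,z)/k(b,c)$, with $\ell$ double roots $y_i$ and $2\ell(d-1)$ further roots $z_j$. By Theorem \ref{guards}(a), the equation $k(y,c)/k(b,c)$ is a guard.

This guard is the general equation of degree $\ell$ with the independent variables $c$ adjoined. By part (a) of the Corollary it is not solvable in type $\dd$. Theorem \ref{descent} therefore gives
\[
k(y,z)\subset k(b,c)^{(\dd,d-1)} .
\]
If $d=1$, the right side is $k(b,c)^{\dd}$, so the guard is solvable in type $\dd$, which we have just excluded. If $d>1$, we remove the independent variables $b$ by part (a) of the Corollary, and obtain $k(z)\subset k(c)^{(\dd,d-1)}$. Then the general equation of degree $2\ell(d-1)$ is solvable in type $(\dd,d-1)$, contrary to the induction hypothesis.
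\end{proof}

For the class of solvable groups and $m=5$ this is inequality \eqref{bound}. Hence a solution of the general equation by $r\ge1$ layers of functions of $d$ variables requires
\[
d>\frac12\Bigl(\frac n5\Bigr)^{1/r},\qquad\text{equivalently}\qquad r>\frac{\log(n/5)}{\log(2d)} .
\]
The table gives the degree $5(2d)^r$ from which such a solution is excluded.

\begin{center}
\begin{tabular}{c | c c c c c}
$r$ & 1 & 2 & 3 & 4 & 5\\
\hline
$d=1$ & 10 & 20 & 40 & 80 & 160\\
$d=2$ & 20 & 80 & 320 & 1280 & 5120\\
$d=3$ & 30 & 180 & 1080 & 6480 & 38880
\end{tabular}
\end{center}

\begin{note}
Theorem \ref{main} also constrains superpositions of unrestricted depth. Let $m=\lfloor n/(2d)^r\rfloor\ge5$, and call a group small if no subgroup of it has $A_m$ as a quotient. Functions whose equations have small group do not contribute to the type. So every solution of \eqref{general} by algebraic functions of $d$ variables contains at least $r+1$ functions, nested one inside another, each of degree at least $m$ and with $A_m$ as a quotient of a subgroup of its Galois group.
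\end{note}

We close with two questions which the method leaves open.

\begin{enumerate}[1)]
\item \textbf{Superpositions of unbounded depth.} To prove that $\RD(n)>d$, one must exclude all the types $(d,\dots,d)$ for a single $n$. A guard has a smaller group than the equation it comes from, so for a given equation the descent of Theorem \ref{descent} stops after a bounded number of steps. A more modest question is whether, for each fixed $r$, the lower bound for $d$ can be raised from the order $n^{1/r}$ to the order $n$.

\item \textbf{Functions of a fixed number of variables.} In Theorems \ref{explicit} and \ref{main} the number of variables of the function grows with the depth. Is there, for every $r$, an algebraic function of three variables which is not a superposition of $r$ layers of algebraic functions of two variables?
\end{enumerate}

\end{document}
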